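\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Hy}{{\mathbb H}^2}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\ep}{\epsilon}
\newcommand{\size}{\operatorname{size}}
\newcommand{\NN}{{\mathcal N}}

\begin{document}

\title{Ending Laminations for Convergence Actions on the Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The limit set of a degenerate Kleinian surface group is a circle pinched along the ending laminations. We show that this picture comes from the topology of the sphere. Let a closed surface group act on $S^2$ as a convergence group, with all finitely generated subgroups of infinite index convex cocompact. After passing to a subgroup of index at most two, we attach ending laminations to the action. Unless both ends carry the same lamination, the limit set admits an equivariant monotone map onto the limit set of a Kleinian group with these ending laminations. This includes the doubly degenerate case. No 3-manifold, curvature bound or Cannon-Thurston map is assumed.
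\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of Results}
Let $S$ be a closed orientable hyperbolic surface, and let $G=\pi_1(S)$ act on $\Hy\cup S^1$. Extending work of Cannon and Thurston \cite{CT} and Minsky \cite{Min}, Mj proved:

\begin{theorem}\cite{Mj1,Mj2}\label{mj}
Let $G\to PSL_2(\mathbb C)$ be discrete and faithful, without parabolics. There is a continuous equivariant map from $S^1$ onto the limit set. It identifies two distinct points exactly when they are the ends of a leaf of an ending lamination, or vertices of one of its complementary polygons.
\end{theorem}

The conclusion is topological, but the proof rests on the bi-Lipschitz model of the quotient 3-manifold \cite{BCM}. We ask what is left when the geometry is removed.

An action on $S^2$ by homeomorphisms is a {\bf convergence action} \cite{GM} if every sequence of distinct elements has a subsequence $g_n$ such that $g_n\to a$ locally uniformly on $S^2\setminus\{b\}$, for some $a,b\in S^2$. The points $a$ form the limit set $\Lambda$. Convergence groups of the circle are conjugate to Fuchsian groups \cite{Tu1,Gab,CJ}. The relation between convergence groups of the sphere and Kleinian groups was studied by Martin and Skora \cite{MS}. For actions that are cocompact on triples it is the subject of Cannon's conjecture, a proof of which has been announced in \cite{OA}. Our concern is the geometrically infinite case.

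We say that a convergence action of $G$ has {\bf no accidental degeneracy} if every finitely generated subgroup $H$ of infinite index is convex cocompact, that is, the inclusion of $H$ extends to an embedding $H\cup\partial H\to G\cup S^2$. In particular all non-trivial elements are loxodromic. For Kleinian groups the condition is equivalent to the absence of parabolics, by tameness and the covering theorem \cite{Bon,Can}.

In Section \ref{ends} we define two {\it ends}, $+$ and $-$, of a convergence action, and we say what it means for an end to be {\it degenerate}. A subgroup of index at most two preserves both ends. We replace $G$ by this subgroup throughout.

\begin{theorem}\label{lam}
Let $G$ act on $S^2$ as a convergence group with no accidental degeneracy. Each degenerate end determines a minimal filling lamination $\lambda_\pm$ on $S$, its ending lamination. If $\Lambda=S^2$, both ends are degenerate.
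\end{theorem}

Our main result is the following.

\begin{theorem}\label{main}
In the setting of Theorem \ref{lam}, suppose that $\lambda_+\ne\lambda_-$ if both ends are degenerate. Then there are a Kleinian representation of $G$, without parabolics and with exactly these ending laminations, and a continuous equivariant surjection
$$\phi:\Lambda\longrightarrow\Lambda_0$$
onto its limit set. The fibers of $\phi$ are connected, and the fiber over each conical limit point is a single point.
\end{theorem}

Thus a minimal action with distinct ending laminations becomes a doubly degenerate Kleinian group once an invariant family of continua is collapsed. The theorem applies, under its hypotheses, to proper actions on any proper hyperbolic geodesic space with boundary $S^2$, with no bound on the local geometry.

For actions on general hyperbolic spaces, Cannon-Thurston maps need not exist \cite{BR}. Minsky and Wang \cite{MW} have developed a theory of ending currents in that generality and relate them to the Cannon-Thurston map when there is one. They show that already in ${\mathbb H}^4$ these currents need not be laminations.

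Absence of accidental degeneracy is necessary for the conclusion of Theorem \ref{main} (Remark \ref{nec}). We do not claim that $\phi$ is injective. We also leave one case open: that in which both ends carry the same lamination and it is not uniquely ergodic.

\subsection{Outline and Applications}
A convergence action lets us compactify $\Hy$ by $S^2$. It also gives a visual distance $d_u(a,b)$ between two points as seen from $u\in\Hy$. A pair $(a,b)$ is an {\it excursion} if it looks small from every point that is not close to $a$ or $b$. For a Kleinian group, this means that the geodesic from $a$ to $b$ runs out an end and comes back. Any two points are joined by a {\it chain} of excursions.

\medskip
\noindent{\bf Scheme of proof of Theorem \ref{main}:}

Step 1) Seen from most of its own points, the distant parts of a long geodesic in $\Hy$ hardly move (Section \ref{osc}). This counting statement takes the place of the area bound for pleated surfaces.

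Step 2) Each long excursion has a type, $+$ or $-$. We take a limit of excursions of one type. A mod 2 intersection formula shows that a typical leaf of the limit is not crossed by visually small excursions of that type, except near its own limit point (Proposition \ref{good}). This is a topological counterpart of Bonahon's intersection lemma \cite{Bon}, and it is where the dimension of the sphere is used.

Step 3) Suppose that a chain looks small in the given action and large in the Kleinian model. Moving along typical leaves, we find two disjoint subchains with the same property, at a bounded loss of distance. After $k$ repetitions there are $2^k$ subchains and the loss is linear in $k$. This gives a contradiction (Section \ref{closed}).

The use of transverse leaves of the ending lamination follows Mj \cite{Mj2}. The formalism of Section \ref{visual} is modelled on Behrstock's inequality \cite{Beh} and on \cite{BBF}, and the towers of Section \ref{towers} are a version of Bowditch's nested annuli \cite{Bow}. Theorem \ref{mj} enters only at the end, to recognize a quotient of the circle as a Kleinian limit set.

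\medskip
\noindent{\bf Application:} The Kleinian group in Theorem \ref{main} depends only on the topological conjugacy class of the action on $\Lambda$ (Corollary \ref{rig}).

\medskip
\noindent{\bf Organization of the paper:} Section \ref{prelim} contains the preliminaries and Step 1. Section \ref{lams} constructs the ending laminations. Section \ref{closed} completes the proofs.

\section{Preliminaries}\label{prelim}

\subsection{Visual Distances}\label{visual}
We write $|x-y|$ for distance in $\Hy$ and fix $o\in\Hy$. By Kneser's theorem \cite{Kn}, the inclusion $O(3)\to{\rm Homeo}(S^2)$ is a homotopy equivalence. Hence the bundle $(\Hy\times S^2)/G$ has an $O(3)$-structure. This gives homeomorphisms $\varphi_x$ of $S^2$, continuous in $x\in\Hy$, such that the pull-backs $\rho_x$ of the round metric form an equivariant family.

For $x\in\Hy$ let $\mu_x$ be the normalized area of $\rho_x$. For $q\in S^2$ let $\mu_q$ be the Dirac mass. Put $M=\Hy\cup S^2$. For $u\in\Hy$ and $x,y\in M$, let $d_u(x,y)$ be the $1$-Wasserstein distance between $\mu_x$ and $\mu_y$ on $(S^2,\rho_u)$. These pseudometrics are equivariant, and $d_u=\rho_u$ on $S^2$. The phrase {\it seen from $u$} refers to $d_u$.

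Declare that $x_n\to q\in S^2$ if $d_o(x_n,q)\to0$. If $g_n$ has attracting point $a$, then $g_nx\to a$ uniformly for $x$ in compact subsets of $\Hy$. So $M$ is compact, and $d_u(x,S^2)$ is small exactly when $|u-x|$ is large. For $X\subset M$ put
$$\size_u(X)=\inf_{q\in S^2}\ \sup_{x\in X}d_u(x,q).$$

\begin{lemma}\label{basic}
Let $\ep,r,c>0$.
\begin{enumerate}
\item[(B)] There is $R(\ep)$ such that, if $|u-v|\ge R(\ep)$, then every $x\in M$ satisfies $d_u(x,v)<\ep$ or $d_v(x,u)<\ep$.
\item[(U)] If $|u-v|\le r$ and $d_u(x,y)$ is small enough, then $d_v(x,y)<\ep$.
\item[(A)] If $|x-y|\le r$ and $|u-x|$ is large enough, then $d_u(x,y)<\ep$.
\item[(T)] If $d_u(v,X)\ge c$ and $\size_u(X)$ is small enough, then $\size_v(X)<\ep$.
\end{enumerate}
The thresholds depend only on $\ep,r,c$ and the action.
\end{lemma}

\begin{proof}
Suppose (B) fails for $u_n,v_n,x_n$ with $|u_n-v_n|\to\infty$. We may assume that $u_n$ and $g_n^{-1}v_n$ are bounded, that $g_n$ has attracting point $a$ and repelling point $b$, and that $x_n\to x\in M$. Then $v_n\to a$ and $x\ne a$, so $\mu_x(\{a\})=0$. Hence $g_n^{-1}x_n$ and $g_n^{-1}u_n$ both tend to $b$, a contradiction. Statements (U) and (A) follow from cocompactness in the same way. Statement (T) follows from (B) when $v$ is far from $u$, and from (U) otherwise.
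\end{proof}

We take $R(\ep)$ to be decreasing in $\ep$, and so large that $d_u(v,S^2)<\ep$ whenever $|u-v|\ge R(\ep)$.

\begin{lemma}\label{order}
Let $a,b\in M$. Let $\Theta\subset\Hy$ be finite and $R(\ep)$-separated, with $d_v(a,b)\ge10\ep$ for all $v\in\Theta$. Then $\Theta$ has a linear order such that $v<w$ implies $d_w(v,a)<\ep$ and $d_v(w,b)<\ep$.
\end{lemma}

\begin{proof}
By (B), we can name any two points of $\Theta$ so that $d_w(v,a)<\ep$. Then $d_w(v,b)\ge\ep$, so $d_v(w,b)<\ep$. Thus exactly one of $v<w$ and $w<v$ holds. If $v<w<y$, then $d_w(v,y)\ge\ep$. So $d_v(y,w)<\ep$ and $d_v(y,b)<2\ep$, which excludes $y<v$.
\end{proof}

\subsection{Counting Oscillations}\label{osc}

\begin{lemma}\label{count}
For every $\ep>0$ there is $C$ with the following property. Let $z,x_0,\dots,x_N\in M$. At most $CN$ points $v\in Go$ admit an interval of indices $J_v$ such that, seen from $v$, the set $\{x_l:l\in J_v\}$ has diameter at least $\ep$ and distance at least $\ep$ from $z$.
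\end{lemma}

\begin{proof}
Put $\ep'=\ep/20$. The orbit $Go$ is a finite union of $R(\ep')$-separated sets. It suffices to show that each of them contains at most $N$ such points $v$. Let $S_t(v)=\{x\in M:d_v(x,z)\ge t\ep\}$.

Suppose $v\ne v'$ and $S_{1/2}(v)$ meets $S_{1/2}(v')$. By (B) we may choose the names so that $d_{v'}(z,v)<\ep'$. By (B) again, $S_{1/4}(v')$ has $d_v$-diameter at most $2\ep'$. It is therefore a proper subset of $S_{1/4}(v)$. We then say that $v'$ is {\it inside} $v$.

We claim that if a family of the intervals $J_v$ has connected intersection graph, then all the corresponding $x_l$ lie in $S_{1/2}(v)$ for a single member $v$. Choose a member with $S_{1/4}(v)$ maximal under inclusion, and remove it. By induction, each component of what remains lies in some $S_{1/2}(v')$, and this set meets $S_1(v)$. By maximality $v'$ is inside $v$. Hence $S_{1/2}(v')\subset S_{1/2}(v)$, which proves the claim.

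It follows that some pair $\{l,l+1\}\subset J_v$ lies in no $J_{v'}$ with $v'$ inside $v$. Otherwise the claim would put all $x_l$, $l\in J_v$, in a set of $d_v$-diameter at most $2\ep'$. Assign such a pair to $v$. Two points with the same pair would be one inside the other, so the assignment is injective.
\end{proof}

\begin{cor}\label{far}
For all $\ep,\eta>0$ there is $W$ with the following property. Let $\gamma\subset\Hy$ be a geodesic segment of length $N\ge W$. Consider the points $x\in\Hy$ for which some subarc of $\gamma\setminus B(x,W)$ has $d_x$-diameter at least $\ep$. They can be covered by $\eta N$ unit balls.
\end{cor}

\begin{proof}
By (U), after decreasing $\ep$, it suffices to count points $x\in Go$. Fix any $z\in M$. Seen from $x$, the given arc has a subarc of diameter at least $\ep/4$ that stays $\ep/4$ away from $z$. Sample $\gamma$ at intervals of a large length $w$. If $W$ is large compared with $w$, then by (A) the hypothesis of Lemma \ref{count} holds for the sampled sequence with constant $\ep/8$. So there are at most $C(N/w+1)$ such points.
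\end{proof}

\subsection{Excursions and Chains}

\begin{defn}
A pair $a,b\in\Hy$ is a {\bf $(\theta,r)$-excursion} if $d_x(a,b)<\theta$ for all $x\in\Hy$ at distance at least $r$ from both $a$ and $b$. We call $r$ its radius and $|a-b|$ its length.
\end{defn}

\begin{lemma}\label{chain}
Let $\theta>0$ and $\kappa=\theta/100$. For all sufficiently large $r$, any $a,b\in\Hy$ are joined by a {\bf chain} $a=w_0,\dots,w_m=b$ with the following properties.
\begin{enumerate}
\item Consecutive points form $(\theta,r)$-excursions.
\item The points $w_k$, $0<k<m$, are $R(\kappa)$-separated and satisfy $d_{w_k}(a,b)\ge\theta/2$. Seen from $w_k$, all earlier points are within $\kappa$ of $a$ and all later points are within $\kappa$ of $b$.
\item If $a_n,b_n\to q\in S^2$, then their chains converge uniformly to $q$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $\{v:d_v(a,b)\ge\theta/2\}$ is compact by (A). Order a maximal $R(\kappa)$-separated subset by Lemma \ref{order}, and add $a$ and $b$. This gives (2).

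For (1), suppose that $x$ is at distance at least $r$ from $w_i$ and $w_{i+1}$, and that $d_x(w_i,w_{i+1})\ge\theta$. If $i>0$, then (B) gives $d_{w_i}(x,b)<2\kappa$, and a second application gives $d_x(w_i,a)<\kappa$. The latter also holds for $i=0$. Likewise $d_x(w_{i+1},b)<\kappa$. So $d_x(a,b)\ge\theta/2$, and $x$ is within $R(\kappa)$ of some $w_j$ with $j\ne i,i+1$. Say $j<i$. For large $r$, (A) gives $d_{w_i}(x,a)<2\kappa$, a contradiction.

For (3), the interior points $w$ leave every compact set by (U). Seen from $w$, one of $a_n,b_n$ is at least $\theta/4$ from $o$. By (B) that point is close to $w$ as seen from $o$.
\end{proof}

\section{Laminations}\label{lams}

From now on the action has no accidental degeneracy. The stabilizer of a fixed point of a loxodromic element is virtually cyclic \cite{Tu2}. So all stabilizers of points of $S^2$ are trivial or infinite cyclic.

\subsection{The Two Ends}\label{ends}
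Let $T\cong PSL_2(\mathbb C)$ be the 6-manifold of ordered triples of distinct points of $S^2$. The group $G$ acts properly on $T$. Let $t_0$ consist of the north pole, the south pole and a point of the equator. The map
$$\Sigma:\Hy\times SO(3)\to T,\qquad \Sigma(x,k)=\varphi_x^{-1}(kt_0),$$
is proper. It defines a locally finite 5-cycle, invariant under $G$ up to sign. Since $H^1(T;\Z)=0$, there is a locally constant integer function $\tau$ off the image of $\Sigma$ whose differences are intersection numbers with $\Sigma$. Each $g\in G$ changes $\tau$ by a constant mod 2. We pass to the subgroup, of index at most two, that preserves $\tau$ mod 2.

Join $t_0$ to each of its permutations by a path in $T$. Choose $\theta_0\le1/10$ so that all triples on these paths are $\theta_0$-separated. Call a triple {\bf thin} if, seen from each $x\in\Hy$, two of its points are less than $\theta_0$ apart. The paths give proper homotopies from $\Sigma$ to its permutations that avoid thin triples. Permutations preserve the orientation of $T$, so on thin triples each of them changes $\tau$ by an integer constant. As they have finite order, the constant is zero. From now on we read $\tau$ mod 2 and call its two values $+$ and $-$.

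\smallskip
\noindent{\bf Constants.} Put $\delta=\theta_0/100$ and $R=R(\delta)$. By (A), choose $R_1\ge2R$ so that $d_v(x,y)<\delta$ when $|x-y|\le R$ and $|v-y|\ge R_1$. By (U), choose $\theta_1\le\delta$ so that $d_v\le3\theta_1$ implies $d_x<\delta$ when $|v-x|\le R+R_1$. {\it All excursions below have $\theta\le\theta_1$ and $r\ge R(\theta_1)+10$.}

Given $r$, choose in turn:
\begin{itemize}
\item $\delta_r<\delta$ so that $d_b\le\delta_r$ implies $d_x<\delta$ when $|x-b|\le r$;
\item $r'=\max(r,R(\delta_r/2))$;
\item $\delta'_r<\delta_r/10$ so that $d_b\le3\delta'_r$ implies $d_x<\delta$ when $|x-b|\le r'$.
\end{itemize}
An excursion $(a,b)$ of radius $r$ is {\bf long} if $|a-b|\ge R(\delta'_r)+3r'$. A {\bf test triple} at $b$ is a triple with
$$d_b(y_1,a)<\delta'_r,\qquad \rho_b(y_1,y_2)\ge3,\qquad\rho_b(y_1,y_3)=\delta_r .$$

\begin{lemma}\label{type}
For a long excursion, all test triples at $a$ and at $b$ are thin and have the same value of $\tau$. We call this value the {\bf type} of the excursion.
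\end{lemma}

\begin{proof}
Consider a test triple at $b$, allowing $3\delta'_r$ in place of $\delta'_r$. If $|x-b|\le r$, then $d_x(y_1,y_3)<\delta$. If $r\le|x-b|\le r'$, then $d_x(y_1,b)<2\delta$, and by (B) one of $y_2,y_3$ is within $\delta$ of $b$ as seen from $x$. If $|x-b|\ge r'$, then two of the three points are at $d_b$-distance at least $\delta_r/2$ from $x$, so they are close as seen from $x$. Thus the triple is thin. Any two test triples at $b$ are joined by a path of such triples.

Now choose $y_1,y_2$ with $d_a(y_1,b)$ and $d_b(y_2,a)$ greater than $\pi-\delta$. By (B), $d_b(y_1,a)$ and $d_a(y_2,b)$ are less than $\delta'_r$. Also by (B), the discs $\{\rho_b(\cdot,y_1)\le\delta_r\}$ and $\{\rho_a(\cdot,y_2)\le\delta_r\}$ have interiors that cover $S^2$, and they meet in an annulus. When $y_3$ is on one boundary circle, $(y_1,y_2,y_3)$ is a test triple at $b$. When it is on the other, $(y_2,y_1,y_3)$ is a test triple at $a$.

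It remains to see that the triple is thin for all $y_3$ in the annulus. This is clear from points $x$ within $r$ of $a$ or $b$. For other $x$, use (B). If $d_a(x,y_1)<\delta$, then $d_x(y_2,y_3)<2\delta$. If $d_b(x,y_2)<\delta$, then $d_x(y_1,y_3)<2\delta$. Otherwise $d_x(y_1,y_2)<3\delta$.
\end{proof}

\begin{defn}
The end $\tau\in\{+,-\}$ is {\bf degenerate} if for every $\theta>0$ there is $r$ such that $(\theta,r)$-excursions of type $\tau$ have unbounded length.
\end{defn}

\subsection{An Intersection Formula}
Call $z\in S^2$ a {\bf viewpoint} if $d_x(o,z)<1$ for all $x$ outside a compact set. Fix a viewpoint and regard $P=S^2\setminus\{z\}$ as a plane. Let $c(x)\in P$ be the $\rho_x$-antipode of $z$, and let $D(x)$ be the $\rho_x$-hemisphere centered at $c(x)$. For a Kleinian group, $c$ corresponds to vertical projection in the upper half space with $z$ at infinity.

Say that $x'$ is {\bf above} $x$ if $d_{x'}(x,z)>\pi/2$. The points above a given compact set form a bounded set. If $c(x)=c(x')$ and $|x-x'|\ge R$, two applications of (B) show that one of $d_{x'}(x,z)$ and $d_x(x',z)$ is less than $\delta$, and the other is greater than $\pi-\delta$. So exactly one of the two points is above the other.

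Triangulate $\Hy$ with triangles of diameter at most 1. After subdividing, replace $c$ by a piecewise linear map in general position, moving each $c(x)$ by a $\rho_x$-distance much smaller than $\delta$. This does not affect our estimates. Points and paths are perturbed into general position. All chains and intersection numbers are taken mod 2.

\begin{lemma}\label{omega}
There are $\omega\in\Z/2$, finite $0$-chains $\Omega_x$ for points $x\in\Hy$, and finite $1$-chains $\Omega_\gamma$ for compact paths $\gamma\subset\Hy$, with the following properties.
\begin{enumerate}
\item $\Omega_x$ has parity $\omega$, and $\partial\Omega_\gamma=\Omega_x+\Omega_y$ if $\gamma$ joins $x$ to $y$.
\item Outside $B(x,R+3)$, the chain $\Omega_x$ consists of the points $x'$ above $x$ with $c(x')=c(x)$. Outside the $(R+3)$-neighborhood of $\gamma$, the chain $\Omega_\gamma$ is swept out by these points as $x$ runs over $\gamma$.
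\item If the end-points of each of $\gamma,\gamma'$ are more than $R+3$ from the other path, then
$$\Omega_\gamma\cdot\gamma'+\Omega_{\gamma'}\cdot\gamma=c(\gamma)\cdot c(\gamma')+\gamma\cdot\gamma'.$$
\end{enumerate}
\end{lemma}

\begin{proof}
For distinct triangles $\Delta,\Delta'$, the set $\{(x,x')\in\Delta\times\Delta':c(x)=c(x')\}$ is a convex polygon. Let $E$ be the sum of the two-dimensional ones. It is invariant under the involution $t$ that exchanges the factors. Off the diagonal, its boundary edges cancel in pairs.

Write $E=A+tA$ by choosing one polygon from each pair exchanged by $t$. If the pair contains points with $|x-x'|\ge R+2$, choose the polygon on which $x'$ is above $x$. Then $\partial A$ is supported in $Y=\{|x-x'|\le R+3\}$. Also $\partial E=\partial A+t\,\partial A$ vanishes, since it is supported on the diagonal, which $t$ fixes.

The midpoint map $Y\to\Hy$ is a proper homotopy equivalence, and the first locally finite homology of a plane is zero. So $\partial A=\partial A'$ for a locally finite chain $A'$ in $Y$. The cycle $A'+tA'$ is sent to zero by the midpoint map, which is $t$-invariant. Hence it bounds in $Y$.

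Put $\Omega=A+A'$. This is a cycle, and the first projection is proper on its support. Let $\omega$ be the degree of that projection. Let $\Omega_x$ and $\Omega_\gamma$ be the second projections of the slices of $\Omega$ over $x$ and $\gamma$. Then (1) and (2) hold.

In (3), the boundary of $\gamma\times\gamma'$ misses $Y$. So the left side is
$$(\Omega+t\Omega)\cdot(\gamma\times\gamma')=E\cdot(\gamma\times\gamma').$$
This counts those crossings of $c(\gamma)$ with $c(\gamma')$ that do not come from crossings of $\gamma$ with $\gamma'$.
\end{proof}

Let $(a,b)$ be a long excursion of radius $r$. By (B) we can name its ends so that $d_b(z,a)<\delta'_r$. We then call $b$ a {\bf lower end}. Let $h(b)$ be the parity of the part of $\Omega_b$ at distance more than $r$ from $b$.

\begin{lemma}\label{height}
There is $\tau_z\in\Z/2$, depending only on $z$, such that every long excursion with lower end $b$ has type $h(b)+\tau_z$.
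\end{lemma}

\begin{proof}
Let $y$ range over a compact connected subset of $P$. By (B), if $c(x)=y$ and $x$ is far from $o$, then either $x$ is above $o$ or $D(x)$ is small as seen from $o$. The points above $o$ form a bounded set. So all the discs $D(x)$ with $c(x)=y$ avoid a fixed neighborhood of $z$. Thus $\tau(z,y,y')$ takes a single value $\tau_z$ for $y'$ near $z$.

A path $(z,y,y'(t))$ meets $\Sigma$ exactly when $c(x)=y$ and $y'(t)\in\partial D(x)$ for some $x$. So $\tau(z,y,y')+\tau_z$ is the mod 2 degree over $y$ of the restriction of $c$ to $\{x:y'\in D(x)\}$.

Apply this to a test triple $(z,c(b),y_3)$, and let $c(x)=c(b)$. If $|x-b|\le r$, then $d_x(y_3,z)<\delta$. If $|x-b|>r$ and $b$ is above $x$, then (B) gives $d_x(y_3,z)<2\delta$. In both cases $y_3\notin D(x)$.

If $|x-b|>r$ and $x$ is above $b$, then $|x-b|>r'$, since otherwise $d_x(b,z)<2\delta$. Then (B) gives $d_b(x,z)<\delta_r/2$, and next $d_x(y_3,b)<\delta$. So $y_3\in D(x)$. The degree is therefore $h(b)$.
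\end{proof}

\subsection{Ideal Points of Typical Leaves are Identified}

\begin{defn}
A geodesic $\ell\subset\Hy$ is {\bf $\tau$-good} if
\begin{enumerate}
\item both ends of $\ell$ converge in $M$ to one point $p(\ell)\in S^2$, and
\item every $q\in S^2\setminus\{p(\ell)\}$ has a neighborhood $U\subset M$ such that no long excursion of type $\tau$, of any radius $r$, has its ends in $U$, on opposite sides of $\ell$, and more than $2r$ from $\ell$.
\end{enumerate}
\end{defn}

\begin{prop}\label{good}
Suppose the end $\tau$ is degenerate. There is a probability measure $\nu$ on $T^1S$, invariant under the geodesic flow, such that the lifts $\ell$ of almost every geodesic are $\tau$-good. Moreover each such $\ell$ is a limit of segments $[a_n,b_n]$, where $(a_n,b_n)$ is a long excursion of type $\tau$ and radius $r_n$, both ends tend to $p(\ell)$, and $|a_n-o|/r_n$ and $|b_n-o|/r_n$ tend to infinity.
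\end{prop}

\begin{proof}
{\bf Step 1: Viewpoints.} Take a limit of $(\theta_1,r)$-excursions with $r$ fixed, one end bounded, and length tending to infinity. This gives $z\in S^2$ with $d_x(o,z)<2\theta_1$ for all distant $x$. Some translate of $z$ is different from $z$ and has the same property. By cocompactness there are $r_1,c_1>0$ such that, for all $a,b\in\Hy$, some viewpoint $z$ satisfies
$$d_a(z,b)\ge c_1,\qquad d_x(a,z)<3\theta_1\ \text{ whenever }|x-a|\ge r_1 .$$

Choose long $(\theta_n,r_n)$-excursions $(a_n,b_n)$ of type $\tau$, with $\theta_n\to0$ and $r_n\ge r_1$. Let $z_n$ be a viewpoint for $(a_n,b_n)$ as above. Take the length $N_n$ of $\gamma_n=[a_n,b_n]$ so large that $b_n$ is a lower end for $z_n$ and $e^{nr_n}=o(N_n)$. The symbols $c,\Omega,\omega,h$ will refer to $z_n$.

\smallskip
{\bf Step 2: A small region.} The chain $\Omega_{a_n}+\Omega_{b_n}$ lies in the closed $r_n$-balls about $a_n$ and $b_n$. Its part near $b_n$ has parity $\omega+h(b_n)$. So does its part near $a_n$, because the total is even. Adding arcs in these two balls, we obtain a cycle
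$$Z_n=\Omega_{\gamma_n}+(\omega+h(b_n))\gamma_n+\text{arcs}.$$
It bounds a unique compactly supported 2-chain $F_n$. We claim:

\smallskip
$(*)$ {\it For each $\eta>0$ there is $W$ such that, for large $n$, the part of $F_n$ more than $W+1$ from $\gamma_n$ is covered by $\eta N_n$ balls of radius $2$.}
\smallskip

Let $K$ be the $W$-neighborhood of $\gamma_n$, with $W$ large. A point $x\in\Omega_{\gamma_n}\setminus K$ is above some point of $\gamma_n$, whereas $d_x(a_n,z_n)<3\theta_1$. So $\gamma_n$ has $d_x$-diameter at least 1. By Corollary \ref{far}, $Z_n\setminus K$ is covered by $m$ unit balls, where $m/N_n$ is as small as we wish.

Enlarge these balls to radius 2, take their union with $K$, and add the bounded complementary components. Call the result $K'$. Outside $K$, the distance from $\gamma_n$ has Laplacian at least $1/2$. Its gradient points into $K'\setminus K$ along $\partial K$, and the rest of the boundary has length $O(m)$. By the divergence theorem, $K'\setminus K$ has area $O(m)$. Each point of $F_n$ more than $W+1$ from $\gamma_n$ is the center of a unit ball in $K'\setminus K$. This proves $(*)$.

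\smallskip
{\bf Step 3: The limit.} Fix $\ep,\eta>0$. By Corollary \ref{far}, and since $\theta_n\to0$, there is $W_1\ge R(\ep)$ such that for large $n$ all $u\in\gamma_n$ outside a set of length $\eta N_n$ satisfy
$$d_u(y,a_n)<\ep\quad\text{for all }y\in\gamma_n\setminus B(u,W_1).$$
If $u,u'$ are two such points and $|u-u'|\ge W_1$, then by (B) no $y\in M$ is $2\ep$ or more from $a_n$ as seen from both. So for each fixed $y$, we have $d_u(y,a_n)<2\ep$ after discarding a further set of length at most $W_1$.

Apply this to the three points $z_n,c(a_n),c(b_n)$. Apply it also to the centers of the balls given by $(*)$ with $\eta/W_1$ in place of $\eta$. Using (A), we find $W_2$ such that, for large $n$ and all $u\in\gamma_n$ outside a set of length $3\eta N_n$, the set
$$X_n(u,W_2)=\{z_n,c(a_n),c(b_n)\}\cup\big((\gamma_n\cup F_n)\setminus B(u,W_2)\big)$$
lies within $3\ep$ of $a_n$ as seen from $u$.

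Impose these conditions for the pairs $(1/k,2^{-k}\eta)$ with $k\le k_n$, where $k_n\to\infty$ slowly. Discard also the points within $nr_n$ of the ends of $\gamma_n$. Let $\nu$ be a weak limit of the normalized length measures of the $\gamma_n$ in $T^1S$. The limit points of the remaining tangent vectors form a closed set of $\nu$-measure at least $1-3\eta$.

Since $\eta$ is arbitrary, almost every $\ell$ arises as follows. After translating and passing to a subsequence, $\gamma_n\to\ell$ and $a_n,b_n\to p\in S^2$. The distances of $a_n,b_n$ from a fixed point $u\in\ell$ are at least $nr_n-1$. And

\smallskip
$(**)$ {\it for each $\ep>0$ there is $W$ such that, for large $n$, the set $X_n(u,W)$ is within $\ep$ of $p$ as seen from $u$.}
\smallskip

In particular both ends of $\ell$ converge to $p$.

\smallskip
{\bf Step 4: Closing up a second excursion.} Let $q\ne p$. Put $\ep=\min(\delta,d_u(p,q)/10)$, and take $W\ge R(\ep)$ from $(**)$. Let $U$ be a small neighborhood of $q$. Suppose that $(a,b)$ is an excursion forbidden by the definition of $\tau$-good, and put $\gamma'=[a,b]$. Let $n$ be large, and name the ends so that $b$ is lower for $z_n$. Then $\gamma_n\cdot\gamma'=1$, and $a,b$ are more than $r+1$ from $\gamma_n$. By $(**)$ we have $a,b\notin F_n$. By Lemma \ref{height}, $h(b)=h(b_n)$.

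Let $V$ be the bounded open set of points that are above $a$ and more than $r$ from both $a$ and $b$. For $x\in\overline V$, (B) gives $d_x(c(a),a)<\theta_1$ and $d_x(c(b),b)<\theta_1$. Hence $\rho_x(c(a),c(b))<3\theta_1$. We construct a path $\alpha\subset P$ from $c(a)$ to $c(b)$ such that
\begin{enumerate}
\item[(i)] $\alpha$ has $d_x$-diameter at most $2\delta$ for all $x\in\overline V$;
\item[(ii)] seen from $u$, the path $\alpha$ is as close to $q$ as we wish, provided $U$ is small.
\end{enumerate}
The choice of $U$ will not depend on $a,b,r$ or $n$.

Fix a small $\ep_1>0$. Suppose first that some $x_0\in\overline V$ has $d_u(x_0,q)<\ep_1$. Order a maximal $R$-separated subset of $\overline V$ from $a$ to $z_n$ by Lemma \ref{order}, and let $v$ be its first point. Let $\alpha$ be the $\rho_v$-geodesic. Each $x\in\overline V$ either is within $R+R_1$ of $v$, or satisfies $d_v(x,z_n)<2\delta$. So (i) follows from the choice of $\theta_1$ or from (B). If $\ep_1$ is small, then $x_0$ is far from $u$, and by (B) it sees $z_n$ close to $u$. It sees $\alpha$ at distance at least 1 from $z_n$. Another application of (B) gives (ii).

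If there is no such $x_0$, let $\alpha$ be the $\rho_u$-geodesic. By (B), $c(a)$ and $c(b)$ are close to $q$ when $U$ is small. This gives (ii), and (T) gives (i).

Let $\Gamma=c^{-1}(\alpha)\cap V$. By (i), $\Gamma$ stays away from the part of $\partial V$ where $d_x(a,z_n)=\pi/2$. Since $b$ is lower, $\overline V$ misses the closed $r$-ball about $b$. By Lemma \ref{omega}(2), the boundary of $\Omega_{\gamma'}+\Gamma$ therefore lies in the closed $r$-balls about $a$ and $b$. Its part near $b$ has parity $\omega+h(b)$. Adding arcs in these balls gives a cycle
$$Z'=\Omega_{\gamma'}+\Gamma+(\omega+h(b))\gamma'+\text{arcs}.$$

\smallskip
{\bf Step 5: The count.} Let $\beta=c(\gamma')+\alpha$, a closed curve in $P$. We claim that, for large $n$,
\begin{equation}\label{three}
\Gamma\cdot\gamma_n=c(\gamma_n)\cdot\alpha,\qquad c(\gamma_n)\cdot\beta=0,\qquad Z'\cdot\gamma_n=0 .
\end{equation}

Let $x\in\gamma_n$ and $c(x)\in\alpha$. Then $d_x(a,c(x))<2\delta$. This follows from (ii) and (U) if $|x-u|<W$, and from (ii), $(**)$ and (B) otherwise. So $x\in V$, which gives the first equality.

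Let $w:P\to\Z/2$ be the winding number of $\beta$. Seen from $u$, the curve $\beta$ and the support of $w$ avoid a ball about $z_n$ whose radius is independent of $n$. By $(**)$, $c(a_n)$ and $c(b_n)$ eventually lie in this ball. So $w$ vanishes at both, which gives the second equality.

For the third, let $V'$ be the bounded set of points above $u$. Let $x$ lie outside a large ball $B$ about $u$, chosen independently of $n$. If $d_x(u,z_n)<1$, then by (A) the point $x$ is above neither $u$ nor any point of $\gamma'$. If $d_x(u,z_n)\ge1$, then (B) shows that $\gamma'$, $\beta$ and the support of $w$ are within $\delta$ of $u$ as seen from $x$. If in addition $c(x)$ lies in $\beta$ or in the support of $w$, then $d_x(u,z_n)>3$.

Consequently, outside $B$, the cycle $Z'$ equals $c^{-1}(\beta)\cap V'$, and this is the boundary of the function $1_{V'}\cdot(w\circ c)$. The complement of $B$ is connected and unbounded. So the compactly supported 2-chain bounded by $Z'$ agrees with this function outside $B$. It therefore vanishes at $a_n$ and $b_n$, which gives the third equality.

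Finally, add $Z_n\cdot\gamma'$ and $Z'\cdot\gamma_n$. The auxiliary arcs do not contribute. The terms involving $\omega+h$ cancel, because $h(b)=h(b_n)$. By Lemma \ref{omega}(3) and \eqref{three},
$$Z_n\cdot\gamma'=c(\gamma_n)\cdot c(\gamma')+\gamma_n\cdot\gamma'+c(\gamma_n)\cdot\alpha=\gamma_n\cdot\gamma'=1.$$
But $Z_n=\partial F_n$ and $a,b\notin F_n$, so $Z_n\cdot\gamma'=0$. This contradiction shows that $\ell$ is $\tau$-good.
\end{proof}

\subsection{Leaves of the Ending Lamination}

\begin{prop}\label{filling}
The support of $\nu$ is a minimal filling lamination $\lambda_\tau$, independent of all choices. For every $q\in S^2$, the $\tau$-good leaves with $p(\ell)\ne q$ are dense in the lift of $\lambda_\tau$.
\end{prop}

\begin{proof}
Suppose that $p(\ell)=q$ on a set of positive measure. By Poincar\'e recurrence, some such $\ell$ returns to a bounded neighborhood of ${\rm Stab}(q)\,o$ at arbitrarily large positive and negative times. As ${\rm Stab}(q)$ is cyclic, $\ell$ is its axis. The two ends of an axis have distinct limits in $M$, a contradiction. This proves the density statement.

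Suppose that two geodesics in the support cross. Then we can find crossing geodesics $\ell,\ell'$ as in Proposition \ref{good} with $p(\ell)\ne p(\ell')$. The excursions approximating $\ell'$ contradict the goodness of $\ell$. So the support is a lamination. The same argument shows that the supports arising from different choices do not cross.

A minimal component that does not fill is carried by a finitely generated subgroup of infinite index. That subgroup is convex cocompact, so the two ends of each leaf of the component have distinct limits in $M$. This is impossible, since the component has positive measure. Hence the support is minimal and filling, and therefore unique.
\end{proof}

\section{The Semiconjugacy}\label{closed}

Assume that $\lambda_+\ne\lambda_-$ if both ends are degenerate. Fix $\theta\le\theta_1$ so small that, for each $r$, the $(\theta,r)$-excursions of non-degenerate type have bounded length. Fix $r$ and $\kappa$ as in Lemma \ref{chain}. A {\bf subchain} is a set of consecutive points of a chain. A {\bf step} is a pair of consecutive points.

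\subsection{The Model}
Let $\widehat\lambda_\pm$ consist of the leaves of $\lambda_\pm$ and the diagonals of its complementary polygons. These are exactly the geodesics that cross no leaf. Put $\widehat\lambda_\pm=\emptyset$ if the end is not degenerate. For $\xi,\eta\in S^1$, write $\xi\sim\eta$ if $\xi=\eta$ or $(\xi,\eta)\in\widehat\lambda_+\cup\widehat\lambda_-$.

Distinct minimal laminations have no asymptotic leaves, so $\sim$ is a closed equivalence relation. The quotient $(\Hy\cup S^1)/\!\sim$ is compact and metrizable. A partition of unity gives it a continuous equivariant family of metrics $d^0_u$, $u\in\Hy$.

Choose disjoint compact neighborhoods $\NN_\pm$ of $\widehat\lambda_\pm$ in $T^1S$. By compactness there is $\ep_0>0$ such that $d^0_x(\xi,\eta)\ge2\ep_0$ whenever the tangent to $(\xi,\eta)$ at $x$ is outside $\NN_+\cup\NN_-$. If $\xi$ is an end of a geodesic contained in $\NN_+$ and $\eta$ is an end of one contained in $\NN_-$, then $\xi\ne\eta$, and by connectedness $(\xi,\eta)$ has such a point $x$.

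For $u\in\Hy$ and a subchain $\sigma$, call $(u,\sigma)$ {\bf wide} if $\sigma$ has $d^0_u$-diameter at least $\ep_0$.

\begin{lemma}\label{steps}
Let $(a_n,b_n)$ be steps with $a_n,b_n\to q\in S^2$. Suppose that they converge in the closed disc to distinct points $\xi,\eta$. Then the steps are eventually long. If infinitely many have type $\tau$, then $\tau$ is degenerate and $(\xi,\eta)\in\widehat\lambda_\tau$.

Consequently, a step with small $\size_u$ has small $d^0_u$-diameter, uniformly in $u$.
\end{lemma}

\begin{proof}
The lengths tend to infinity, so $\tau$ is degenerate. If $(\xi,\eta)$ crossed $\lambda_\tau$, it would cross a $\tau$-good leaf $\ell$ with $p(\ell)\ne q$. For large $n$ the steps would then contradict goodness. The last statement follows by cocompactness.
\end{proof}

\begin{lemma}\label{amplify}
For every $\ep>0$ there are $\ep',c>0$ with the following property. If $\size_u(\sigma)<\ep'$ and $\sigma$ has $d^0_u$-diameter at least $\ep$, then there is $u'$ such that $(u',\sigma)$ is wide and $d_u(u',\sigma)\ge c$.
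\end{lemma}

\begin{proof}
Otherwise take counterexamples $(u_n,\sigma_n)$ with $\ep'=c=1/n$. We may assume that $u_n$ converges and that $\sigma_n\to q\in S^2$. We may also assume that $\sigma_n$ has a Hausdorff limit $X\subset S^1$ in the closed disc. Then $X$ contains points $\xi\not\sim\eta$. It suffices to find wide pairs $(u'_n,\sigma_n)$ such that $u'_n$ converges to a point of $M$ other than $q$.

If a geodesic with both ends in $X$ leaves $\NN_+\cup\NN_-$ at a point $x$, take $u'_n=x$. Otherwise, by the remark above, all these geodesics lie in the same neighborhood, say $\NN_+$.

The geodesic $(\xi,\eta)$ crosses a $+$-good leaf $\ell$ with $p(\ell)\ne q$. So for large $n$ some step $(w_n,w'_n)$ of $\sigma_n$ has its ends on opposite sides of $\ell$. The distance from $\sigma_n$ to $\ell$ tends to infinity by (A). Hence this step is long, and it has type $-$. Let $x_n=[w_n,w'_n]\cap\ell$. If $x_n$ had a bounded subsequence, Lemma \ref{steps} would give a geodesic of $\widehat\lambda_-$ with ends in $X$. Therefore $x_n\to p(\ell)$, and $\size_{x_n}(\sigma_n)\to0$ by (T).

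Translate $x_n$ into a compact set and pass to a limit. The translates of $\ell$ converge to a leaf of $\lambda_+$. The points of $\sigma_n$ that tended to $\xi$ have bounded projection to $\ell$, so their translates converge to an end of this leaf. By Lemma \ref{steps}, the translates of $w_n$ converge to an end of a geodesic of $\widehat\lambda_-$. The geodesic joining these two ends leaves $\NN_+\cup\NN_-$. Translating back, we obtain wide pairs $(u'_n,\sigma_n)$ with $|u'_n-x_n|$ bounded. Then $u'_n\to p(\ell)\ne q$.
\end{proof}

\begin{cor}\label{split}
There are $\ep_*,c_*>0$ with the following property. If $(u,\sigma)$ is wide and $\size_u(\sigma)<\ep_*$, then there are wide pairs $(u_1,\sigma_1)$ and $(u_2,\sigma_2)$, with $\sigma_1,\sigma_2$ disjoint subchains of $\sigma$ and $d_u(u_i,\sigma_i)\ge c_*$.
\end{cor}

\begin{proof}
By Lemma \ref{steps}, we may assume that every step has $d^0_u$-diameter less than $\ep_0/10$. So $\sigma$ has two disjoint subchains of $d^0_u$-diameter at least $\ep_0/3$. Apply Lemma \ref{amplify} to each.
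\end{proof}

\subsection{Towers}\label{towers}
A {\bf tower} from $u$ to $\sigma$ is a sequence $y_1,\dots,y_m\in\Hy$, with $m\ge2$ and $|y_i-y_{i+1}|\ge R(\kappa)$, such that
\begin{gather*}
d_{y_1}(u,y_2)\ge\theta/6,\qquad d_{y_i}(y_{i-1},y_{i+1})\ge\theta/3\quad(1<i<m),\\
d_{y_m}(y_{m-1},w)\ge\theta/3\quad(w\in\sigma).
\end{gather*}
By induction and (B), for $i\ge2$ the point $y_i$ sees $u$ and all earlier $y_j$ within $\kappa$ of $y_{i-1}$. For $i<m$ it sees $\sigma$ within $\kappa$ of $y_{i+1}$. In particular the earlier $y_j$ are within $2\kappa$ of $S^2$ as seen from $y_i$. Since $d_y(y,S^2)=\pi/2$, the points of a tower are uniformly separated. Also $d_{y_i}(u,w)\ge\theta/4$ for $i\ge2$ and $w\in\sigma$, so by (A) the length $m$ is bounded in terms of $u$ and $\sigma$.

Let $L(u,\sigma)$ be the greatest length of a tower, or zero if there is none.

\begin{lemma}\label{depth}
\begin{enumerate}
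\item If $L(u,\sigma)$ is large, then $\size_u(\sigma)$ is small.
\item If $d_u(u',\sigma)\ge c$, then $L(u',\sigma)\ge L(u,\sigma)-C(c)$.
\item Among any $n$ disjoint subchains of $\sigma$ there is one, $\sigma'$, with $L(u,\sigma')\ge L(u,\sigma)+n/2-C$. Here $C$ does not depend on $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Some $y_i$ with $i\ge2$ is far from $u$. By (B), $\sigma$ is close to $y_i$ as seen from $u$.

(2) We may assume that a longest tower is long in terms of $c$. Then $|y_i-u|\ge R(\min(c/2,\kappa))$ for some $i$ with $2\le i\le C(c)$. By (B), $\sigma$ is within $c/2$ of $y_i$ as seen from $u$. So $d_u(u',y_i)\ge c/2$, and $d_{y_i}(u',u)<\kappa$. Hence $y_i,\dots,y_m$ is a tower from $u'$.

(3) Let $y$ be the last point of a longest tower, or $y=u$ if there is none. Let $a,b$ be the ends of the chain containing $\sigma$. For interior points $w_k,w_l$ with $k<l$, (B) and Lemma \ref{chain}(2) give
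$$d_{w_k}(y,b)<2\kappa\qquad\text{or}\qquad d_{w_l}(y,a)<2\kappa .$$
So there is $k_0$ such that the first inequality holds for all $k<k_0$ and the second for all $l>k_0$.

One of the two outermost subchains, $\sigma'$, is separated from the index $k_0$ by at least $n/2-2$ points of $\sigma$. Discard boundedly many of these points at the start, so that the first remaining one is at least $R(\kappa)$ from $y$. Append the remaining points to the tower, in order towards $\sigma'$. The condition at $y$ holds because the new points lie in $\sigma$. At each new point the relevant distance is at least $\theta/2-3\kappa\ge\theta/3$. So we have a tower from $u$ to $\sigma'$.
\end{proof}

\begin{prop}\label{narrow}
There is $\ep>0$ such that no wide pair has $\size_u(\sigma)<\ep$.
\end{prop}

\begin{proof}
By (T), for every $k$ there is $\ep_k>0$ such that Corollary \ref{split} can be applied $k$ times in succession to any wide pair with $\size_u(\sigma)<\ep_k$. This gives $2^k$ wide pairs whose subchains are disjoint. Apply Lemma \ref{depth}(3) at $u$, and then Lemma \ref{depth}(2) to each of the $k$ changes of base point. One of the pairs, $(u',\sigma')$, satisfies
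$$L(u',\sigma')\ge L(u,\sigma)+m_k,\qquad m_k=2^{k-1}-C-k\,C(c_*).$$
Note that $m_k\to\infty$.

First fix $k$ with $m_k\ge0$. By Lemma \ref{depth}(1), choose $L_0$ so that $L(u,\sigma)\ge L_0$ implies $\size_u(\sigma)<\ep_k$. A wide pair with $L\ge L_0$ would yield another one with $L\ge L_0$ and a strictly shorter subchain. This cannot continue forever. So every wide pair has $L<L_0$.

Now fix $k$ with $m_k\ge L_0$. A wide pair with $\size_u(\sigma)<\ep_k$ would yield a wide pair with $L\ge L_0$. So there is none.
\end{proof}

\subsection{Proofs of the Main Theorems}

\begin{proof}[Proof of Theorem \ref{main}]
Let $a_n,b_n\in\Hy$ converge to $q\in\Lambda$, and let $\sigma_n$ be their chains. By Lemma \ref{chain}(3), $\size_o(\sigma_n)\to0$. If $d^0_o(a_n,b_n)$ did not tend to zero, Lemma \ref{amplify} and (T) would give wide pairs of arbitrarily small size. This contradicts Proposition \ref{narrow}.

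Thus all sequences in $\Hy$ that converge to $q$ have the same limit $\phi(q)\in S^1/\!\sim$. The map $\phi$ is equivariant and onto. It is continuous by a diagonal argument.

By Thurston's double limit theorem and \cite{Oh}, there is a Kleinian representation without parabolics that has any prescribed pair of distinct minimal filling laminations as ending laminations. The same holds for a single such lamination, with the other end geometrically finite. If neither end is degenerate, take the Fuchsian representation. By Theorem \ref{mj}, the limit set $\Lambda_0$ is equivariantly homeomorphic to $S^1/\!\sim$.

For $\xi\in S^1$, let $I(\xi)\subset\Lambda$ be the set of limits in $M$ of sequences in $\Hy$ tending to $\xi$. It is a nested intersection of closures of half-planes, so it is a continuum. The fiber of $\phi$ over a class is the union of the sets $I(\xi)$ for $\xi$ in that class. A leaf $(\xi,\eta)$ is a limit of good leaves $\ell_n$, and any limit point of $p(\ell_n)$ lies in $I(\xi)\cap I(\eta)$. The points of a class are connected by leaves. So the fibers are connected.

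Finally let $y\in\Lambda_0$ be conical. Choose $g_n$ with $g_ny\to y'$ and $g_nx\to y''\ne y'$ for all $x\ne y$. Pass to a subsequence with an attracting point $a\in\Lambda$. Then $\phi(a)=y''$. Hence every point of $\phi^{-1}(y)$ is the repelling point, and the fiber is a single point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lam}]
The first statement is Proposition \ref{filling}. For the second, suppose that the end $-$ is not degenerate. If $+$ is not degenerate either, then all points of $\Lambda_0$ are conical, and $\Lambda$ is a circle by Theorem \ref{main}.

Otherwise take a $+$-good leaf $\ell$. Suppose that sequences on opposite sides of $\ell$ converge to the same point $q\ne p(\ell)$ of $S^2$. Their chains converge to $q$ and contain steps across $\ell$ whose lengths tend to infinity. These steps can have neither type. So the limit sets of the two sides of $\ell$ are disjoint in $\Lambda\setminus\{p(\ell)\}$. Each contains both fixed points of some loxodromic element. Hence $\Lambda\setminus\{p(\ell)\}$ is disconnected, and $\Lambda\ne S^2$.
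\end{proof}

\begin{remark}\label{nec}{\rm
Suppose that a convergence action admits a continuous equivariant map from $\Lambda$ onto the limit set of a Kleinian representation without parabolics. Each finitely generated subgroup of infinite index is convex cocompact in that representation, so its limit points are conical. The last paragraph of the proof of Theorem \ref{main} shows that the map is injective over these points. Hence the action has no accidental degeneracy.}
\end{remark}

\begin{remark}{\rm
If $\lambda_+=\lambda_-$ is uniquely ergodic, almost every leaf is good for both types. The proof of Theorem \ref{main} then runs with a single lamination, and gives a singly degenerate Kleinian factor.}
\end{remark}

\subsection{Application: Rigidity}

\begin{cor}\label{rig}
Consider two actions of $G$ as in Theorem \ref{main} that are topologically conjugate on their limit sets. Their Kleinian factors are quasiconformally conjugate, possibly after a reflection. If the limit sets are all of $S^2$, the factors are conjugate in ${\rm Isom}({\mathbb H}^3)$.
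\end{cor}

\begin{proof}
The topology of $\Hy\cup\Lambda$ is determined by the action on $\Lambda$. By the proof of Theorem \ref{main}, $\sim$ is the equivalence relation generated by the condition $I(\xi)\cap I(\eta)\ne\emptyset$. So the two actions have the same set of ending laminations. By the Ending Lamination Theorem \cite{BCM}, a Kleinian surface group is determined by its ending laminations and conformal boundary. Changing the conformal boundary is a quasiconformal deformation. If $\Lambda=S^2$, there is no conformal boundary, by Theorem \ref{lam}.
\end{proof}

\end{document}
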